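# Willmore spheres and the Willmore flow in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\geq3$, we prove that the Willmore flow and the area-preserving Willmore flow of a sphere in $\mathbb R^n$ with energy below $8\pi$ exist for all times and converge exponentially to a round sphere. The proof uses a constrained Łojasiewicz–Simon inequality that holds on entire sublevel sets of the energy. We also show that the energy of a Willmore sphere in $\mathbb R^n$ is always a multiple of $4\pi$, and we describe those with energy below $16\pi$.

**Keywords:** Willmore flow, higher codimension, fixed area, energy quantization, Łojasiewicz–Simon inequality.

**MSC (2020):** 53E40 (primary), 53C42, 53C43, 35B40 (secondary).

## 1 Introduction and main results

Let $f\colon\Sigma\to\mathbb R^n$, $n\geq3$, be a smooth immersion of a closed connected surface, with mean curvature vector $H$, area measure $\mu$ and area $\mathcal A(f)$. Its *Willmore energy* is
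$$\mathcal W(f)=\frac14\int_\Sigma|H|^2\,d\mu .$$
One has $\mathcal W\geq4\pi$, with equality exactly for round spheres. If $A^0$ is the trace-free second fundamental form, then Gauss–Bonnet gives
$$\overline{\mathcal W}(f):=\int_\Sigma|A^0|^2\,d\mu=2\mathcal W(f)-4\pi\chi(\Sigma),\tag{1.1}$$
and the density $|A^0|^2d\mu$ is Möbius invariant. The $L^2$-gradient of $\overline{\mathcal W}$ is
$$\mathbf W(f)=\Delta H+Q(A^0)H,\qquad Q(A^0)\xi=\sum_{i,j}\langle A^0_{ij},\xi\rangle A^0_{ij},$$
where $\Delta$ is the normal Laplacian. Solutions of $\mathbf W(f)=0$ are *Willmore immersions*, and *Willmore spheres* if $\Sigma=\mathbb S^2$.

Kuwert and Schätzle developed the theory of the gradient flow of $\overline{\mathcal W}$ in $\mathbb R^n$ and proved convergence to a round sphere for energies close to $4\pi$ [KS01, KS02]. For spheres in $\mathbb R^3$ they reached the threshold $8\pi$ [KS04], which is sharp by [Bl09]. Their proof ends with Bryant's classification of Willmore spheres [Br84]. It carries over to $\mathbb R^4$ by Montiel's classification [Mo00] and the removability results of [KS07, Ri08]. In general codimension, only the small-energy theorem has been available, to our knowledge. For later developments see [KSch21] on estimates at small energy, [MS25] on spheres above $8\pi$, and [BS26] on boundary value problems.

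Constrained flows have been studied for fixed area [Ja14], fixed volume [Ru23] and fixed isoperimetric ratio [Ru24]. Of these constraints, area is the one that makes sense in every codimension. We consider
$$\partial_tf=-\mathbf W(f)+\lambda H,\tag{1.2}$$
where either $\lambda=0$ (the *Willmore flow*) or
$$\lambda=\frac{\int\langle\mathbf W(f),H\rangle\,d\mu}{\int|H|^2\,d\mu}\tag{1.3}$$
(the *area-preserving Willmore flow*).

We call $f\colon\mathbb S^2\to\mathbb R^n$ an *inverted hyperbola* if, up to reparametrization and Möbius transformations, it compactifies a complex curve $z\mapsto zb_1+z^{-1}b_2$, where $b_1,b_2$ is a basis of $\mathbb C^2=\mathbb R^4\subset\mathbb R^n$. These are Willmore spheres of energy $8\pi$, so they are stationary for both flows. Our first result extends the theorem of Kuwert and Schätzle to every codimension.

**Theorem 1.1.** *Let $n\geq3$, and let $f_0\colon\mathbb S^2\to\mathbb R^n$ be an immersion with $\mathcal W(f_0)\leq8\pi$ that is not an inverted hyperbola. Then both flows starting at $f_0$ exist for all times. Without reparametrization, they converge smoothly and exponentially fast to an embedding onto a round sphere.*

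*If $\mathcal W(f_0)\leq8\pi-\delta$, there is $c=c(n,\delta)>0$ such that for all $t\geq0$*
$$c\leq\frac{\mathcal A(f_t)}{\mathcal A(f_0)}\leq\frac1c,\qquad \mathcal W(f_t)-4\pi\leq e^{-ct/\mathcal A(f_0)^2}\big(\mathcal W(f_0)-4\pi\big).\tag{1.4}$$

The uniform bounds (1.4) appear to be new even for $n=3$. They come from the following inequality.

**Theorem 1.2.** *For $n\geq3$ and $\delta>0$ there is $C=C(n,\delta)$ such that every immersion $f\colon\mathbb S^2\to\mathbb R^n$ with $\mathcal W(f)\leq8\pi-\delta$ satisfies*
$$\mathcal W(f)-4\pi\leq C\,\mathcal A(f)^2\int|\mathbf W(f)-\lambda H|^2\,d\mu\qquad\text{for all }\lambda\in\mathbb R .$$

Our treatment of the constraint is Rupp's [Ru23, Section 4.2], where it is traced back to [DKS02]. The energy is scale invariant and the constraint is not, so testing with a dilation expresses the multiplier through the velocity. In [Ru23] this identity gives time integrability of the multiplier and hence unconstrained blow-ups. A local constrained Łojasiewicz–Simon inequality then yields convergence, following [CFS09].

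We apply the identity to a single immersion, where it says that the constrained gradient controls the full gradient. The blow-up can then be performed without reference to a flow, and the resulting inequality is global.

To identify the blow-up, we need to know the critical values of $\mathcal W$.

**Theorem 1.3.** *Every Willmore sphere $f\colon\mathbb S^2\to\mathbb R^n$, $n\geq3$, satisfies $\mathcal W(f)\in4\pi\mathbb N$.*

**Theorem 1.4.** *Let $f\colon\mathbb S^2\to\mathbb R^n$ be a Willmore sphere with $\mathcal W(f)<16\pi$. Then one of the following holds.*

1. *There is a point $x_0$ with $k\leq3$ preimages such that $(f-x_0)/|f-x_0|^2$ is a minimal surface, and $\mathcal W(f)=4\pi k$.*
2. *$\mathcal W(f)=12\pi$, and $f$ lies in a round $4$-sphere or an affine $4$-space.*

*Moreover, the Willmore spheres of energy $8\pi$ are exactly the inverted hyperbolas.*

Quantization for $n=3$ and $n=4$ follows from the classifications in [Br84, Mo00]. Willmore spheres admitting a dual surface were classified in [Ej88] and those in $\mathbb S^5$ in [MWW17]. A structure theorem for all $n$ is given in [MPW25]. We use none of these classifications, and we know of no earlier proof of Theorem 1.3 for general $n$.

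Our proof of Theorem 1.3 writes the energy as a period of the Cartan $3$-form of the Möbius group. Topological formulas of this kind are known for harmonic spheres in compact groups and symmetric spaces [Va88, BR90], see also [Hi02]. The family of flat connections we use is that of [He98]. Theorem 1.4 follows from a degree estimate for two holomorphic differentials, which go back to [Br84, Ej88, MWW17].

The paper is organized in the following way. Section 2 collects the geometric background and the scaling identity. Theorems 1.3 and 1.4 are proved in Sections 3 and 4. We construct the blow-up in Section 5, prove Theorem 1.2 in Section 6, and prove Theorem 1.1 in Section 7. The higher order estimates are in the appendix.

## 2 Preliminaries

### 2.1 Immersed surfaces in $\mathbb R^n$

We write $g$ for the induced metric, $N$ for the normal bundle and $\nabla$ for the induced connections. The shape operator is defined by $\langle A_\xi X,Y\rangle=\langle A(X,Y),\xi\rangle$, and $A^0_\xi$ is its trace-free part. The equations of Gauss, Codazzi and Ricci give
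$$K=\tfrac14|H|^2-\tfrac12|A^0|^2,\qquad \operatorname{div}A^0=\tfrac12\nabla H,\qquad R^\perp(X,Y)\xi=A(X,A_\xi Y)-A(Y,A_\xi X).\tag{2.1}$$
For spheres, $\int|A|^2d\mu=4\mathcal W-8\pi$. Integrals over subsets of $\mathbb R^n$ are taken over their preimages, and $\|\cdot\|_p$ is the $L^p(\mu)$-norm.

Testing the first variation of area with $f/\max\{|f|,r\}^2$ gives Simon's identity [Si93]:
$$\frac{\mu(B_r)}{r^2}+\frac1{16}\int_{\mathbb R^n\setminus B_r}\Big|H+\frac{4f^\perp}{|f|^2}\Big|^2d\mu=\frac1{16}\int_{\mathbb R^n\setminus B_r}|H|^2d\mu-\frac1{2r^2}\int_{B_r}\langle H,f\rangle\,d\mu .\tag{2.2}$$
Young's inequality and the limit $r\to0$ give, for every $x_0\in\mathbb R^n$,
$$\mu(B_r(x_0))\leq\mathcal W(f)\,r^2,\qquad \mathcal W(f)=4\pi\,\#f^{-1}(x_0)+\frac14\int\Big|H+\frac{4(f-x_0)^\perp}{|f-x_0|^2}\Big|^2d\mu.\tag{2.3}$$
The last term is the Willmore energy of the inverted surface $(f-x_0)/|f-x_0|^2$. By [Si93, Lemma 1.1],
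$$\operatorname{diam}f(\Sigma)\leq C(n)\sqrt{\mathcal A(f)\mathcal W(f)}.\tag{2.4}$$

We also need two estimates that hold in every codimension.

**Proposition 2.1** ([KS01, Proposition 2.6 and Lemma 2.8]). *There are $\varepsilon_0(n)>0$ and $C(n)$ with the following property. If $\gamma$ is a cutoff function on $\Sigma$ with $|\nabla\gamma|\leq\Lambda$ and $\int_{[\gamma>0]}|A^0|^2d\mu<\varepsilon_0$, then*
$$\int\big(|\nabla^2A|^2+|A|^4|A^0|^2\big)\gamma^4d\mu\leq C\int|\mathbf W(f)|^2\gamma^4d\mu+C\Lambda^4\int_{[\gamma>0]}|A|^2d\mu .\tag{2.5}$$
*Without any smallness assumption, every normal-valued tensor $T$ on a closed surface satisfies*
$$\|T\|_\infty^4\leq C\|T\|_2^2\int\big(|\nabla^2T|^2+|H|^4|T|^2\big)d\mu,\tag{2.6}$$
*where $C$ may also depend on the order of $T$.*

### 2.2 The flow and its Lagrange multiplier

For every smooth initial immersion, each of the two flows has a unique maximal smooth solution on an interval $[0,T)$. This is classical for $\lambda=0$. After an integration by parts, the multiplier (1.3) contains only three derivatives of $f$, and its denominator is at least $16\pi$. Hence the usual fixed point argument for normal graphs applies to it as well, cf. [Ja14, Ru23, Ru24].

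Both flows are invariant under the rescaling $r^{-1}f(r^4t,\cdot)$. With $V=\partial_tf$ we have $\frac d{dt}\mathcal A=-\int\langle H,V\rangle\,d\mu$, which vanishes under (1.3). In both cases, therefore,
$$\frac d{dt}\overline{\mathcal W}(f_t)=-\|V\|_2^2.\tag{2.7}$$

The next lemma is the analogue for area of the scaling identity in [Ru23].

**Lemma 2.2.** *Let $f$ be an immersion of a closed connected surface, $\lambda\in\mathbb R$, and $V=-\mathbf W(f)+\lambda H$. Then, with $C=C(n)$,*
$$|\lambda|\leq C\,\mathcal W(f)^{1/2}\|V\|_2,\qquad\|\mathbf W(f)\|_2\leq C\,\mathcal W(f)\|V\|_2 .$$

*Proof.* Fix $p\in f(\Sigma)$. Dilations about $p$ preserve $\overline{\mathcal W}$ and scale $\mathcal A$ quadratically. Thus $\int\langle\mathbf W(f),f-p\rangle\,d\mu=0$ and $\int\langle H,f-p\rangle\,d\mu=-2\mathcal A$, so
$$2\lambda\mathcal A(f)=-\int\langle V,f-p\rangle\,d\mu .$$
The first estimate follows from Cauchy–Schwarz and (2.4). The second follows from the first, since $\|H\|_2=2\mathcal W^{1/2}$. ∎

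### 2.3 The conformal Gauss map

Let $\mathbb L=\mathbb R^n\oplus\mathbb Re_0\oplus\mathbb Re_\infty$ be Minkowski space, where $e_0,e_\infty$ are null, orthogonal to $\mathbb R^n$, and satisfy $\langle e_0,e_\infty\rangle=-1$. Möbius transformations act on its null lines by Lorentz transformations. For a vector field $w$ along $f$ and a normal field $\xi$, set
$$\sigma=f+e_0+\tfrac12|f|^2e_\infty,\qquad\tilde w=w+\langle w,f\rangle e_\infty,\qquad Y_\xi=\tilde\xi+\tfrac12\langle H,\xi\rangle\sigma .$$
Then $\sigma$ is null and $\langle\sigma,e_\infty\rangle=-1$. The map $w\mapsto\tilde w$ is an isometry onto $\{\sigma,e_\infty\}^\perp$. Moreover,
$$d\sigma(X)=\widetilde{df(X)},\qquad\nabla^2\sigma=\tilde A+g\,e_\infty .$$

The vectors $Y_\xi$ form a spacelike subbundle $\mathcal Y\cong N$ of $\Sigma\times\mathbb L$. Its orthogonal complement is
$$\mathcal Y^\perp=d\sigma(T\Sigma)\oplus\operatorname{span}\{\sigma,\Delta\sigma\},\tag{2.8}$$
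and the second summand is a Lorentzian plane. The space (2.8) is unchanged when $\sigma$ is multiplied by a positive function, so $\mathcal Y$ is Möbius equivariant.

The following lemma is the well-known harmonicity of the conformal Gauss map [Br84, Ej88]. We include the computation because its constants matter.

**Lemma 2.3.** *We have $\partial_XY_\xi=Y_{\nabla_X\xi}+B_X\xi$, where*
$$B_X\xi=-d\sigma(A^0_\xi X)+\tfrac12\langle\nabla_XH,\xi\rangle\sigma\in\mathcal Y^\perp .$$
*For an orthonormal tangent basis, $\sum_i\langle B_{e_i}\xi,B_{e_i}\xi\rangle=|A^0_\xi|^2$. With respect to the induced connections on $\mathcal Y$ and $\mathcal Y^\perp$,*
$$(\operatorname{div}B)\xi=\tfrac12\langle\mathbf W(f),\xi\rangle\sigma .$$

*Proof.* The formula for $B$ follows from $\partial_X\tilde\xi=\widetilde{\nabla_X\xi}-d\sigma(A_\xi X)$. The second claim holds because $\sigma$ is null and orthogonal to $d\sigma$.

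At a point where $\nabla e_i=0$ and $\nabla\xi=0$, the terms containing $d\sigma$ in $\sum_i\partial_{e_i}(B_{e_i}\xi)$ cancel by the Codazzi equation. What remains is
$$-\widetilde{Q(A^0)\xi}+\tfrac12\langle\Delta H,\xi\rangle\sigma=-Y_{Q(A^0)\xi}+\tfrac12\langle\mathbf W(f),\xi\rangle\sigma .$$
Project this onto $\mathcal Y^\perp$. ∎

## 3 Quantization of the energy

Let $G$ be the identity component of the Lorentz group of $\mathbb L$. For a map $\Phi$ into $G$, put
$$\Omega(\Phi)=\operatorname{tr}\big(\Phi^{-1}d\Phi\wedge\Phi^{-1}d\Phi\wedge\Phi^{-1}d\Phi\big).$$
This is the pullback of a closed $3$-form on $G$.

**Lemma 3.1.** *Let $n\geq5$. Then $\pi_2(G)=0$, and $\int_{\mathbb S^3}\Omega(\Phi)\in48\pi^2\mathbb Z$ for every piecewise smooth $\Phi\colon\mathbb S^3\to G$.*

*Proof.* The group $G$ deformation retracts onto $SO(n+1)$. Hence $\pi_2(G)=0$, and $\pi_3(G)$ is generated by the unit quaternions acting by left multiplication on $\mathbb R^4\subset\mathbb R^{n+1}$.

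For this generator, $\Phi^{-1}d\Phi=\mathbf i\theta_1+\mathbf j\theta_2+\mathbf k\theta_3$ with an orthonormal coframe of the unit sphere $\mathbb S^3$. Its cube is $-6\,\theta_1\wedge\theta_2\wedge\theta_3$ times the identity of $\mathbb R^4$. So the period is $\pm6\cdot4\cdot2\pi^2=\pm48\pi^2$. ∎

**Lemma 3.2.** *Let $\Phi\colon[0,\pi]\times\mathbb S^2\to G$ be smooth, $F_t=\Phi(t,\cdot)$ and $\omega_t=F_t^{-1}dF_t$. Then*
$$\int_{[0,\pi]\times\mathbb S^2}\Omega(\Phi)=-3\int_0^\pi\!\!\int_{\mathbb S^2}\operatorname{tr}(\partial_t\omega_t\wedge\omega_t)\,dt .$$

*Proof.* With $\chi=F_t^{-1}\partial_tF_t$ we have $\Omega(\Phi)=3\,dt\wedge\operatorname{tr}(\chi\,\omega\wedge\omega)$ and $\partial_t\omega=d\chi+\omega\chi-\chi\omega$. Stokes' theorem and $d\omega=-\omega\wedge\omega$ give
$$\int_{\mathbb S^2}\operatorname{tr}(d\chi\wedge\omega)=\int_{\mathbb S^2}\operatorname{tr}(\chi\,\omega\wedge\omega).$$
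On the other hand, $\operatorname{tr}((\omega\chi-\chi\omega)\wedge\omega)=-2\operatorname{tr}(\chi\,\omega\wedge\omega)$. Adding these proves the claim. ∎

*Proof of Theorem 1.3.* Including $\mathbb R^n$ in a larger Euclidean space, we may assume $n\geq5$.

**Step 1: a global frame.** Since $T\mathbb S^2\oplus\mathbb R$ is trivial, (2.8) shows that $\mathcal Y^\perp$ has a global Lorentz frame. The bundle $\mathcal Y\cong N$ is stably trivial and has rank at least three, so it is trivial over $\mathbb S^2$.

Fix $p_0\in\mathbb S^2$. We obtain $F\colon\mathbb S^2\to G$ with $F(p_0)=I$ such that $F(p)$ maps the splitting $\mathcal Y^\perp_{p_0}\oplus\mathcal Y_{p_0}$ to $\mathcal Y^\perp_p\oplus\mathcal Y_p$. Let $J$ be the reflection that equals $I$ on $\mathcal Y^\perp_{p_0}$ and $-I$ on $\mathcal Y_{p_0}$.

Write $F^{-1}dF=\alpha+\beta$, with $\alpha$ block diagonal and $\beta$ off-diagonal. The two blocks of $\beta$ represent $B$ and minus its adjoint. By Lemma 2.3 and $\mathbf W(f)=0$,
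$$\sum_i\operatorname{tr}\beta(e_i)^2=-2|A^0|^2,\qquad d{*\beta}+\alpha\wedge{*\beta}+{*\beta}\wedge\alpha=0.\tag{3.1}$$

**Step 2: a path of frames.** The Maurer–Cartan equation splits into
$$d\alpha+\alpha\wedge\alpha+\beta\wedge\beta=0,\qquad d\beta+\alpha\wedge\beta+\beta\wedge\alpha=0 .$$
Put $\beta_t=\cos t\,\beta+\sin t\,{*\beta}$. Then $\beta_t\wedge\beta_t=\beta\wedge\beta$. Together with (3.1), this shows that $\omega_t=\alpha+\beta_t$ satisfies $d\omega_t+\omega_t\wedge\omega_t=0$.

As $\mathbb S^2$ is simply connected, there is a unique smooth family $F_t\colon\mathbb S^2\to G$ with $F_t^{-1}dF_t=\omega_t$ and $F_t(p_0)=I$. By uniqueness, $F_0=F$ and $F_\pi=JFJ$.

**Step 3: the period.** We have $\partial_t\omega_t={*\beta_t}$, and the product of an off-diagonal and a block diagonal matrix is trace-free. Hence
$$\operatorname{tr}(\partial_t\omega_t\wedge\omega_t)=\operatorname{tr}({*\beta_t}\wedge\beta_t)=-\sum_i\operatorname{tr}\beta(e_i)^2\,d\mu=2|A^0|^2\,d\mu .$$
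By Lemma 3.2, the integral of $\Omega$ over $[0,\pi]\times\mathbb S^2$ equals $-6\pi\overline{\mathcal W}(f)$.

Since $\pi_2(G)=0$, the map $F$ extends to $\bar F\colon B^3\to G$, and $J\bar FJ$ extends $F_\pi$. Attaching these two balls to the cylinder gives a piecewise smooth map $\mathbb S^3\to G$. The balls carry opposite orientations and $\Omega(J\bar FJ)=\Omega(\bar F)$, so their contributions cancel.

Lemma 3.1 yields $\overline{\mathcal W}(f)\in8\pi\mathbb Z$. By (1.1), $\mathcal W(f)\in4\pi\mathbb N$. ∎

**Remark 3.3.** For $n\geq4$ every value $4\pi k$ occurs: invert the complex curve $z\mapsto\big(z,\sum_{j=1}^{k-1}(z-j)^{-1}\big)$. Passing to the double cover, we also find that Willmore projective planes in $\mathbb R^n$ have energy in $2\pi\mathbb N$.

## 4 Willmore spheres below $16\pi$

Let $f$ be a Willmore sphere that is not round. It is real analytic in conformal coordinates $z=x+iy$, in which $g=e^{2u}|dz|^2$. We extend $\langle\cdot,\cdot\rangle$ complex bilinearly and write $(\xi,\eta)=\langle\xi,\bar\eta\rangle$. The operator $\nabla_{\bar z}$ makes $N_{\mathbb C}$ a holomorphic bundle with Chern connection $\nabla$.

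Set $\phi=A(\partial_z,\partial_z)$ and $\psi=\nabla_zH$. Then $|A^0|^2=8e^{-4u}|\phi|^2$, and the open set $U=\{\phi\neq0\}$ is dense. The equations (2.1) become
$$\nabla_{\bar z}\phi=\tfrac14e^{2u}\psi,\qquad2u_{z\bar z}=2e^{-2u}|\phi|^2-\tfrac18e^{2u}|H|^2,\tag{4.1}$$
$$R\xi:=[\nabla_z,\nabla_{\bar z}]\xi=2e^{-2u}\big(\langle\bar\phi,\xi\rangle\phi-\langle\phi,\xi\rangle\bar\phi\big).\tag{4.2}$$
We have $\Delta H=4e^{-2u}\nabla_{\bar z}\psi+2e^{-2u}RH$ and $Q(A^0)H=4e^{-4u}(\langle\bar\phi,H\rangle\phi+\langle\phi,H\rangle\bar\phi)$. So the Willmore equation reads
$$\nabla_{\bar z}\psi=-2e^{-2u}\langle\bar\phi,H\rangle\phi.\tag{4.3}$$

### 4.1 A degree estimate

Let $\mathcal K$ be the canonical bundle, which has degree $-2$, and let $\mathcal B$ be $\Lambda^2N_{\mathbb C}$ or $N_{\mathbb C}\otimes N_{\mathbb C}$. A nonzero holomorphic section of $\mathcal K^k\otimes\mathcal B$ generates a holomorphic line subbundle of $\mathcal B$ of degree at least $2k$. Let $s$ be a local unit section of this subbundle and $\Pi$ the projection onto its orthogonal complement. The Chern–Weil formula gives
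$$2k\leq\frac1\pi\int\big((Rs,s)-|\Pi\nabla_zs|^2\big)\,dx\,dy .\tag{4.4}$$
We will compare this with
$$\frac1\pi\int2e^{-2u}|\phi|^2\,dx\,dy=\frac{\overline{\mathcal W}(f)}{4\pi}.\tag{4.5}$$

**Lemma 4.1.** *If $\mathcal W(f)<16\pi$, then $\phi\wedge\psi\equiv0$.*

*Proof.* By (4.1) and (4.3), $\phi\wedge\psi\,dz^3$ is holomorphic. Suppose it is nonzero. Away from its zeros, write $s=s_1\wedge s_2$ with $s_1,s_2$ orthonormal. By (4.2),
$$(Rs,s)=(Rs_1,s_1)+(Rs_2,s_2)\leq2e^{-2u}|\phi|^2 .$$
Now (4.4) and (4.5) give $\overline{\mathcal W}(f)\geq24\pi$, that is, $\mathcal W(f)\geq16\pi$. ∎

### 4.2 The quartic differential

Assume from now on that $\phi\wedge\psi\equiv0$. On $U$ write $\psi=-2a\phi$, so that $a\partial_z$ is a vector field. From (4.1) and (4.3),
$$\nabla_{\bar z}\phi=-\tfrac12e^{2u}a\phi,\qquad a_{\bar z}=e^{-2u}\langle\bar\phi,H\rangle+\tfrac12e^{2u}a^2.\tag{4.6}$$
The function $\rho=a_z+2u_za-\frac18|H|^2$ on $U$ does not depend on the coordinate.

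**Lemma 4.2.** *The differential $q=\rho\,\phi\otimes\phi\,dz^4$ extends to a holomorphic section of $\mathcal K^4\otimes N_{\mathbb C}\otimes N_{\mathbb C}$.*

*Proof.* Differentiating $\psi=-2a\phi$ gives
$$\rho\,\phi\otimes\phi=\tfrac12\big(\nabla_z\phi\otimes\psi-\nabla_z\psi\otimes\phi\big)-u_z\,\psi\otimes\phi-\tfrac18|H|^2\phi\otimes\phi,$$
so $q$ extends smoothly. By (4.6) and the conjugate of the first equation in (4.1),
$$(\partial_z+2u_z)a_{\bar z}=\tfrac14\langle\bar\psi,H\rangle-2e^{-2u}|\phi|^2a+e^{2u}a(a_z+2u_za).$$
Insert this and the second equation in (4.1) into
$$\rho_{\bar z}=(\partial_z+2u_z)a_{\bar z}+2u_{z\bar z}a-\tfrac14\langle\bar\psi,H\rangle .$$
The result is $\rho_{\bar z}=e^{2u}a\rho$. With (4.6), this shows that $q$ is holomorphic on $U$, and hence everywhere. ∎

**Lemma 4.3.** *If $q\equiv0$, then $(f-x_0)/|f-x_0|^2$ is minimal for some $x_0\in\mathbb R^n$.*

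*Proof.* On $U$, put $X=a\partial_z+\bar a\partial_{\bar z}$ and
$$\tau=e_\infty+\tfrac12\tilde H+d\sigma(X)+\big(\tfrac12|X|^2+\tfrac18|H|^2\big)\sigma .$$
This is a null section of $\mathcal Y^\perp$ with $\langle\tau,\sigma\rangle=-1$. We have
$$\partial_z\tilde H=\tilde\psi-\tfrac12|H|^2\sigma_z-2e^{-2u}\langle\phi,H\rangle\sigma_{\bar z},$$
$$\partial_z\big(d\sigma(X)\big)=(a_z+2u_za)\sigma_z+\overline{a_{\bar z}}\,\sigma_{\bar z}+a\tilde\phi+\tfrac12e^{2u}\bar a\big(e_\infty+\tfrac12\tilde H\big).$$
Using $\psi=-2a\phi$, $|X|^2=e^{2u}|a|^2$ and (4.6), we obtain
$$\partial_z\tau=\tfrac12e^{2u}\bar a\,\tau+\rho\,\sigma_z\pmod\sigma .$$
Here $\rho=0$, and pairing with $\tau$ shows that the $\sigma$-term vanishes as well. Thus $\mathbb R\tau$ is a locally constant null line orthogonal to $\mathcal Y$. By analyticity, one fixed null line is orthogonal to $\mathcal Y$ on all of $\mathbb S^2$.

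Apply a Möbius transformation sending this line to $\mathbb Re_\infty$. For the transformed surface, $0=\langle Y_\xi,e_\infty\rangle=-\frac12\langle H,\xi\rangle$, so it is minimal. Since $f$ itself is not minimal, the line represents a finite point $x_0$. ∎

*Proof of Theorem 1.4.* A round sphere satisfies alternative 1 with $k=1$. Otherwise Lemmas 4.1 and 4.2 apply. If $q\equiv0$, alternative 1 follows from Lemma 4.3 and (2.3).

Suppose $q\not\equiv0$. We use (4.4) with $k=4$ and $s=\phi\otimes\phi/|\phi|^2$, for which
$$(Rs,s)=4e^{-2u}\Big(|\phi|^2-\frac{|\langle\phi,\phi\rangle|^2}{|\phi|^2}\Big).$$
By (4.5), $\overline{\mathcal W}(f)\geq16\pi$, that is, $\mathcal W(f)\geq12\pi$. Theorem 1.3 forces equality. Hence $\langle\phi,\phi\rangle=0$, and $\nabla_z\phi$ is a multiple of $\phi$ on $U$.

The real normal vectors orthogonal to $\phi$ therefore form a parallel bundle of rank $n-4$ over $U$, which is flat by (4.2). For a local parallel section $\xi$ of it, Lemma 2.3 gives $dY_\xi=0$. So $\sigma$ is orthogonal to a fixed spacelike $(n-4)$-dimensional subspace, first locally and then globally by analyticity. This is alternative 2.

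Finally, let $\mathcal W(f)=8\pi$. Then alternative 1 holds with $k=2$. The inverted surface is a conformal harmonic immersion $h$ of $\mathbb C\setminus\{0\}$ that grows like $|z|^{\pm1}$ at the two ends. Hence
$$h=\operatorname{Re}(zb_1+z^{-1}b_2)+c\log|z|+d,\qquad b_1,b_2\in\mathbb C^n\setminus\{0\},\quad c,d\in\mathbb R^n.$$
Conformality means $\langle b_i,b_i\rangle=\langle b_i,c\rangle=0$ and $|c|^2=2\langle b_1,b_2\rangle$.

If $c\neq0$, the $c$-component of $h/|h|^2=f-x_0$ is comparable to $|z|^2\log|z|$ near $z=0$, which contradicts the smoothness of $f$. Thus $c=0$, and $b_1,b_2$ span an isotropic subspace. They are linearly independent because $h_z$ has no zeros. An isotropic $2$-plane is the $(1,0)$-space of an orthogonal complex structure on a real $4$-space, so $f$ is an inverted hyperbola. The converse follows from (2.3). ∎

## 5 Construction of the blow-up

Fix $\delta>0$. In this section, $f_j\colon\mathbb S^2\to\mathbb R^n$ are immersions and $p_j\in\mathbb S^2$ are points with
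$$\mathcal W(f_j)\leq8\pi-\delta,\qquad f_j(p_j)=0,\qquad\|A_j\|_\infty+\min\big\{\|\mathbf W(f_j)\|_2,\|\nabla^2A_j\|_2\big\}\leq C.\tag{5.1}$$

**Lemma 5.1.** *After passing to a subsequence and reparametrizing, $f_j$ converges locally in $C^2$ and weakly in $W^{4,2}_{\rm loc}$ to a proper immersion $\hat f\colon\hat\Sigma\to\mathbb R^n$, and $p_j\to\hat p\in\hat\Sigma$. Let $\Sigma_0$ be the component containing $\hat p$.*

*If $\Sigma_0$ is compact, then $\hat\Sigma=\Sigma_0\cong\mathbb S^2$ and the convergence is global. Otherwise $\Sigma_0$ is complete and has genus zero. If $\|\mathbf W(f_j)\|_2\to0$, then $\hat f$ is a smooth Willmore immersion.*

*Proof.* By (2.3), the integral of $|A_j|^2$ over balls of a fixed small radius is less than $\varepsilon_0$. Summing (2.5) over a covering by such balls shows that $\|\nabla^2A_j\|_2$ is bounded in either case of (5.1). So is $\|\nabla A_j\|_2$, since $\|\nabla A\|_2^2\leq C\|A\|_2\|\nabla^2A\|_2$.

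We use the local form of Langer's compactness theorem [Bre15], see also [KS01, Theorem 4.2]. It states that proper immersions with locally bounded area and bounded second fundamental form subconverge locally in $C^1$, after reparametrization, to a proper immersion. The convergence takes place in graph charts of uniform size. In these charts our graphs are bounded in $W^{4,2}$, which gives the stated convergence.

The reparametrizations embed every compact domain of $\hat\Sigma$ into $\mathbb S^2$, so $\Sigma_0$ has genus zero. If $\Sigma_0$ is compact, its image is open and closed, hence all of $\mathbb S^2$. Properness implies completeness.

In the graph charts, $\mathbf W$ is linear in the third and fourth derivatives, so it passes to the limit weakly. A $W^{4,2}$ solution of $\mathbf W=0$ is smooth by elliptic bootstrapping. ∎

The next argument follows [KS04, Section 5], with Theorem 1.3 in place of Bryant's classification.

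**Proposition 5.2.** *If $\|\mathbf W(f_j)\|_2\to0$, then $\hat f|_{\Sigma_0}$ is a round sphere or a plane.*

*Proof.* If $\Sigma_0$ is compact, the limit is a Willmore sphere with energy below $8\pi$, so it is round by Theorem 1.3. Assume that $\Sigma_0$ is not compact.

**Step 1: there is one end, of multiplicity one.** Passing to the limit in (2.2) gives, for almost every $r$,
$$\frac{\hat\mu(B_r)}{r^2}\leq2\pi-\frac\delta4+\frac1{2r^2}\int_{B_r}|\hat H||\hat f|\,d\hat\mu .$$
By Cauchy–Schwarz and (2.3), the last term is at most $C(s)r^{-2}+C\|\hat H\|_{L^2(\mathbb R^n\setminus B_s)}$ for each fixed $s$. Since $\hat H\in L^2$, it tends to zero as $r\to\infty$. Therefore $\limsup_{r\to\infty}\hat\mu(B_r)/(\pi r^2)<2$.

We use the following theorem of Huber and Müller–Šverák [MŠ95, Section 4.2]. A complete connected oriented surface immersed in $\mathbb R^n$ with $\int|A|^2d\mu<\infty$ is conformally a closed Riemann surface with finitely many punctures. Each end has a conformal coordinate $z\to\infty$, with metric $e^{2u}|dz|^2$, and numbers $m\in\mathbb N$ and $b>0$ such that
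$$e^u|z|^{1-m}\to mb,\qquad|\hat f||z|^{-m}\to b.\tag{5.2}$$
Such an end contributes $m$ to the limit of $\hat\mu(B_r)/(\pi r^2)$. Hence $\Sigma_0$ has a single end, with $m=1$, and is conformally $\mathbb C$.

**Step 2: the inverted surface is smooth.** Choose $x_0\notin\hat f(\hat\Sigma)$ and put $\bar f=(\hat f-x_0)/|\hat f-x_0|^2$ on $\Sigma_0$. This is a Willmore immersion. By (2.3) and Fatou's lemma, $\mathcal W(\bar f)\leq8\pi-\delta$.

By (5.2), the conformal factor of $\bar f$ in the coordinate $\zeta=1/z$ is bounded above and below near $\zeta=0$. So $\bar f$ extends to a Lipschitz map on $\mathbb S^2$ with Laplacian in $L^2$. It is therefore a conformal $W^{2,2}$ immersion.

Near $\zeta=0$, the first variation of $\mathcal W$ at $\bar f$ in a direction $\Psi$ has the form
$$\int\big(P_2\cdot D^2\Psi+P_1\cdot D\Psi\big),\qquad P_2\in L^2,\quad P_1\in L^1 .$$
It vanishes for constant $\Psi$, and for $\Psi$ vanishing near $\zeta=0$. Given any smooth $\Psi$ on $\mathbb S^2$, subtract $\Psi(0)$ and cut off at $|\zeta|\sim r$. The error is at most
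$$C\|P_2\|_{L^2(|\zeta|<2r)}+C\|P_1\|_{L^1(|\zeta|<2r)},$$
which tends to zero with $r$. Thus $\bar f$ is critical for all smooth variations.

By Rivière's regularity theorem [Ri08, Ri14], a conformal $W^{2,2}$ immersion into $\mathbb R^n$ that is critical for $\mathcal W$, and whose conformal factor is bounded above and below, is smooth. So $\bar f$ is a Willmore sphere with energy below $8\pi$, and it is round by Theorem 1.3. Since $\Sigma_0$ is not compact, $\hat f|_{\Sigma_0}$ is a plane. ∎

## 6 The constrained Łojasiewicz–Simon inequality

The blow-up first gives a pointwise curvature estimate.

**Proposition 6.1.** *There is $C=C(n,\delta)$ such that every immersion $f\colon\mathbb S^2\to\mathbb R^n$ with $\mathcal W(f)\leq8\pi-\delta$ satisfies*
$$\|A\|_\infty^4\leq C\Big(\min\big\{\|\mathbf W(f)\|_2^2,\|\nabla^2A\|_2^2\big\}+\mathcal A(f)^{-2}\Big).$$

*Proof.* All terms scale in the same way. If the claim fails, we therefore find a sequence as in (5.1) with
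$$\|A_j\|_\infty=|A_j|(p_j)=1,\qquad\mathcal A(f_j)\to\infty,$$
and with either $\|\mathbf W(f_j)\|_2\to0$ or $\|\nabla^2A_j\|_2\to0$. In Lemma 5.1 we then have $|\hat A|(\hat p)=1$. The component $\Sigma_0$ is not compact, since the areas diverge.

In the first case, Proposition 5.2 shows that $\Sigma_0$ is a plane, a contradiction.

In the second case $\|\nabla A_j\|_2\to0$, so $|\hat A|\equiv1$ on $\Sigma_0$. A complete noncompact surface with bounded second fundamental form has infinite area. This contradicts $\int|\hat A|^2d\hat\mu<\infty$. ∎

*Proof of Theorem 1.2.* By (1.1) and Lemma 2.2, it suffices to show
$$\overline{\mathcal W}(f)\leq C\mathcal A(f)^2\|\mathbf W(f)\|_2^2 .$$
Otherwise there are $f_j$ with $\mathcal W(f_j)\leq8\pi-\delta$, $\mathcal A(f_j)=1$ and
$$\|\mathbf W(f_j)\|_2^2<\overline{\mathcal W}(f_j)/j.\tag{6.1}$$
By Proposition 6.1, (5.1) holds after translations. The diameters are bounded by (2.4), so the limit is compact. By Proposition 5.2, a subsequence converges in $C^2$ to a round sphere of area one.

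For large $j$ we thus have $\overline{\mathcal W}(f_j)<\varepsilon_0$ and $|A_j|\geq1$ everywhere. Estimate (2.5) with $\gamma\equiv1$ gives
$$\overline{\mathcal W}(f_j)\leq\int|A_j|^4|A^0_j|^2\,d\mu_j\leq C\|\mathbf W(f_j)\|_2^2,$$
which contradicts (6.1). ∎

## 7 Convergence to the sphere

*Proof of Theorem 1.1.* Let $f$ be the maximal solution on $[0,T)$, and put $V=\partial_tf$.

Suppose first that $\mathcal W(f_0)=8\pi$. By Theorem 1.4, $f_0$ is not a Willmore sphere. Lemma 2.2 then gives $V(0)\neq0$, and by (2.7) the energy drops below $8\pi$ immediately. After a time shift and a rescaling, we may therefore assume $\mathcal W(f_0)\leq8\pi-\delta$ and $\mathcal A(f_0)=1$.

**Step 1: area and energy.** By Theorem 1.2,
$$\overline{\mathcal W}^{1/2}\leq C\mathcal A\|V\|_2 .$$
As long as $\overline{\mathcal W}>0$, this and (2.7) give
$$\Big|\frac d{dt}\log\mathcal A\Big|\leq C\frac{\|V\|_2}{\mathcal A}\leq C\frac{\|V\|_2^2}{\overline{\mathcal W}^{1/2}}=-2C\frac d{dt}\overline{\mathcal W}^{1/2}.$$
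If $\overline{\mathcal W}$ reaches zero, the flow is stationary from then on. In either case $|\log\mathcal A(f_t)|\leq C(n,\delta)$. Consequently $\frac d{dt}\overline{\mathcal W}\leq-c\,\overline{\mathcal W}$, which proves (1.4) on $[0,T)$. In particular,
$$\int_t^T\|V\|_2^2\,ds\leq\overline{\mathcal W}(f_t)\leq8\pi e^{-ct}.\tag{7.1}$$

**Step 2: curvature.** From now on, constants may depend on $f_0$ and on the order of differentiation. Proposition 6.1 and Lemma 2.2 yield
$$\|A\|_\infty^4+\lambda^2\leq C\big(1+\|V\|_2^2\big).$$
Let $y_m=\|\nabla^mA\|_2^2$. Lemma A.1 below gives
$$y_m'+y_{m+2}\leq C\big(1+\|V\|_2^2\big)y_m .$$
The quantity $y_0$ is bounded, and integration by parts gives $y_m\leq\varepsilon y_{m+2}+C(\varepsilon)y_0$. Hence
$$y_m'+y_m\leq C+C\|V\|_2^2\,y_m .$$
By (7.1) and Gronwall's lemma, each $y_m$ is bounded on $[0,T)$.

Proposition 6.1 now bounds $\|A\|_\infty$ in terms of $y_2$, and (2.6) bounds every $\|\nabla^mA\|_\infty$. It follows that $\lambda$ and all $\|\nabla^mV\|_\infty$ are bounded on $[0,T)$.

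**Step 3: convergence.** Integration by parts gives $\|\nabla^mV\|_2^2\leq C\|V\|_2\|\nabla^{2m}V\|_2\leq C\|V\|_2$. With (2.6) this implies $\|\nabla^mV\|_\infty\leq C\|V\|_2^{1/2}$. Applying Hölder's inequality on unit time intervals and using (7.1), we obtain
$$\int_t^T\|\nabla^mV\|_\infty\,ds\leq Ce^{-ct/4}.\tag{7.2}$$

Since $\partial_tg=-2\langle A,V\rangle$, the metrics are uniformly equivalent on $[0,T)$. The time derivative of the Christoffel symbols is a contraction of $\nabla A\otimes V$ and $A\otimes\nabla V$. By induction on the order, as in [KS02, pp. 331–332], all coordinate derivatives of $f$ stay bounded, and (7.2) holds for the coordinate derivatives of $V$ as well.

Thus $f_t$ converges in $C^\infty$ to an immersion $f_T$ as $t\nearrow T$. If $T$ were finite, we could continue the flow from $f_T$. Hence $T=\infty$, and the convergence is exponential by (7.2). By (1.4), $\mathcal W(f_\infty)=4\pi$, so $f_\infty$ is an embedding onto a round sphere. ∎

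## Appendix A Higher order estimates

**Lemma A.1.** *Let $f$ solve (1.2) on a closed surface, with any continuous function $\lambda(t)$. Then $y_m=\|\nabla^mA\|_2^2$ satisfies*
$$y_m'+y_{m+2}\leq C(n,m)\big(\|A\|_\infty^4+\lambda^2\big)y_m\qquad\text{for all }m\geq0 .$$

*Proof.* Following [KS02], let $P^m_r$ denote a sum of contractions $\nabla^{i_1}A*\dots*\nabla^{i_r}A$ with $i_1+\dots+i_r=m$. Under a normal velocity $V$, the variation of $\nabla^mA$ is linear in $V$ and has the form
$$\nabla^{m+2}V+\sum_{i+j+k=m}\nabla^iA*\nabla^jA*\nabla^kV .$$
The contribution of $-\mathbf W(f)$ is computed in [KS02, Section 2]. Adding that of $\lambda H$ gives
$$\partial_t^\perp\nabla^mA+\Delta^2\nabla^mA=P_3^{m+2}+P_5^m+\lambda\big(P_1^{m+2}+P_3^m\big).$$
Multiply by $\nabla^mA$ and integrate by parts. Commuting derivatives produces factors $A*A$, and the variation of the metric produces factors $A*V$. Hence
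$$y_m'+2y_{m+2}=\int\big(P_3^{m+2}+P_5^m+\lambda P_1^{m+2}+\lambda P_3^m\big)*\nabla^mA\,d\mu .\tag{A.1}$$

We use Hamilton's interpolation inequality [Ha82, Section 12], see also [KS02, Corollary 5.5]. For $r\geq2$ and $0\leq i_1,\dots,i_r\leq k$ with sum $2k$, it gives
$$\int|\nabla^{i_1}A|\cdots|\nabla^{i_r}A|\,d\mu\leq C\|A\|_\infty^{r-2}y_k .$$
The terms in (A.1) fall into three groups.

- By Cauchy–Schwarz, those containing $\nabla^{m+2}A$ are at most $C(\|A\|_\infty^2+|\lambda|)\sqrt{y_my_{m+2}}$.
- The remaining terms from $P_3^{m+2}$ are at most $C\|A\|_\infty^2y_{m+1}\leq C\|A\|_\infty^2\sqrt{y_my_{m+2}}$.
- Those from $P_5^m$ and $\lambda P_3^m$ are at most $C(\|A\|_\infty^4+|\lambda|\|A\|_\infty^2)y_m$.

Young's inequality completes the proof. ∎
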